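\documentclass[11pt,a4paper,leqno]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BT}{\mathbb{T}}
\newcommand{\ve}{\varepsilon}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\id}{\operatorname{id}}
\newtheorem{defin}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{theo}{Theorem}
\newtheorem{corol}{Corollary}

\begin{document}
\title{Integrability of area-preserving maps with a convergent Birkhoff normal form}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We study a real analytic area-preserving map near an elliptic fixed point with irrational rotation number, or near an invariant circle with Bruno rotation number, assuming that its Birkhoff normal form is not linear. It is proved that the map is integrable as soon as the normal form converges. This answers a question of Eliasson in dimension two, and yields the divergence of the normal form for the H\'enon map and the standard map. The proof attaches a Newton polygon and an irregularity to every resonance. The irregularities turn out to be so small that the action of the complex invariant circles is determined by its asymptotic expansion.
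\end{abstract}

\section{Introduction}

In 1920, Birkhoff \cite{B} showed that an area-preserving map is formally conjugate, near a non-resonant elliptic fixed point, to a rotation whose angle is a formal power series in the radius. We prove here that, unless this series is constant, its convergence is enough to make the map integrable (see Definition~\ref{dint}).

Some notation is needed first. We write $\BT=\BR/\BZ$ and $e_k(\theta)=e^{2\pi ik\theta}$. The Fourier coefficients of a periodic function $P$ are $P_k$, and its mean is $\langle P\rangle=P_0$. Rational numbers $p/q$ are in lowest terms, with $q\ge1$. A holomorphic function is called real if it is real at real points. An irrational number with convergents $p_i/q_i$ is a Bruno number if $\sum q_i^{-1}\log q_{i+1}<\infty$.

We consider germs of maps $F$ of two types.
\begin{itemize}
\item Type 1: $F$ is defined near $\Sigma=\{0\}\subset\BC$, $F(0)=0$, and $DF(0)$ is the rotation by $2\pi\omega_0$. We use the polar coordinates $z=\sqrt I\,e^{2\pi i\theta}$.
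\item Type 2: $F$ is defined near the circle $\Sigma=\{I=0\}$ of $\BT_\theta\times\BR_I$, and $F(\theta,0)=(\theta+\omega_0,0)$.
\end{itemize}
The first two assumptions are
\begin{itemize}
\item[A$_1$)] $F$ is real analytic and preserves $dI\wedge d\theta$,
\item[A$_2$)] $\omega_0$ is irrational, and in Type 2 it is a Bruno number.
\end{itemize}
The formal theory is classical (see \cite{B,K}).

\begin{prop}\label{pbnf}
There is a unique real formal series $B(I)=\omega_0I+\cdots$ such that a formal area-preserving change of variables conjugates $F$ to $(\theta,I)\mapsto(\theta+B'(I),I)$. In Type 1 the change of variables is a series in $z,\bar z$ tangent to the identity. In Type 2 it is a series in $I$, with coefficients analytic in $\theta$, equal to the identity on $\Sigma$. It can be matched to any finite order by a real analytic area-preserving change of variables.
\end{prop}

The series $B$ is the Birkhoff normal form of $F$. If $B=\omega_0I$ and $\omega_0$ is Diophantine, then $F$ is analytically linearizable (R\"ussmann \cite{R}; see also \cite{EFK}). We deal with the other normal forms:
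\begin{itemize}
\item[A$_3$)] $B'$ is not constant.
\end{itemize}

\begin{defin}\label{dint}
We call $F$ integrable if there is a $C^\infty$ function $\mathcal I=I+o(I)$ near $\Sigma$, real analytic outside $\Sigma$, such that $\mathcal I\circ F=\mathcal I$.
\end{defin}

A neighborhood of $\Sigma$ is then the union of $\Sigma$ and of analytic invariant circles. Siegel \cite{S} proved that normalizing transformations diverge generically. About $B$ itself, Eliasson raised two questions (see \cite{PM,EFK,K}):
\begin{itemize}
\item[a)] Can $B$ diverge?
\item[b)] Can $B$ converge for a map which is not integrable?
\end{itemize}

On a), P\'erez-Marco \cite{PM} showed that divergence is either impossible or generic. Gong \cite{G} and Fayad \cite{F} constructed divergent examples, and Krikorian \cite{K} proved that divergence is generic. Koval \cite{Ko} studies an inverse problem for billiards. On b), de la Llave and Saprykina \cite{LS} proved integrability for Hamiltonians with zero frequency and a special convergent normal form. The result closest to ours is again in \cite{K}: for twist maps in dimension two, the convergence of $B$ forces the set not covered by invariant curves to have an abnormally small measure. To our knowledge it has remained open whether this set must be empty. We show that it must, with no twist condition beyond A$_3$), and at a fixed point with no arithmetic condition.

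Our argument has some resemblance to the method of Lastra and Tahara \cite{LT} for totally characteristic equations, whose term ``irregularity'' we adopt. They expand the solution in powers of a variable $t$, measure the losses in the recursion with a Newton polygon, and show that the relevant quantity is the ratio of a loss to the valuation gained with it. They then rule out cancellations by isolating terms of one sign. We work with the action of the invariant circles of $F$. The loss is here a pole at a resonance $p/q$, the valuation is $q$, and the terms of one sign form a sum of squares.

Several ideas are borrowed. Complex frequencies, and the question of quasianalytic dependence on them, go back to Kolmogorov and Herman \cite{H}; see \cite{MS,CMS}. The use of harmonic measure to compare normal forms, and of a residue to control a resonant term, is due to Krikorian \cite{K}. The vanishing of resonant terms along a circle of periodic points is an observation of Poincar\'e. For billiards, a passage from continuous to analytic foliations is the subject of \cite{O}.

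Section~\ref{s2} introduces the action and its Newton polygons, and states Theorems~\ref{main} and~\ref{tq}. Section~\ref{s3} contains the preparatory proofs. Theorem~\ref{tq} is proved in Section~\ref{s4} and Theorem~\ref{main} in Section~\ref{s5}. Section~\ref{s6} extends the result to the boundary of a convex billiard.

\section{Main result}\label{s2}

\subsection{On the action of complex invariant circles}

A function $S(\theta,I)$, periodic in $\theta$, \emph{generates} the map $(\theta,I)\mapsto(\theta_1,I_1)$ defined by
\begin{equation}\label{gen}
I=I_1+S_\theta(\theta,I_1),\qquad \theta_1=\theta+S_I(\theta,I_1).
\end{equation}
Such a map is \emph{exact}: it preserves the action $\oint I\,d\theta$ of closed curves. Conversely, an exact map for which $(\theta,I_1)$ are coordinates is generated by a primitive of
\begin{equation}\label{form}
(I-I_1)\,d\theta+(\theta_1-\theta)\,dI_1 .
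\end{equation}

Let $L$ be a large absolute constant, to be fixed in Section~\ref{s3}, and let $0<\delta\le1/2$. We say that $S=N(I)+P(\theta,I)$ satisfies $(\mathrm S_\delta)$ at the frequency $\omega=N'(J)\in\BC$ if $N$ and $P$ are holomorphic on
$$W=\{|\im\theta|<|\im\omega|+2\delta,\ |I-J|<\delta\}$$
and satisfy there
$$\delta\le|N''|\le\delta^{-1},\qquad |P|\le\ve\le\delta^L. \leqno{\quad(\mathrm S_\delta)}$$
A \emph{small circle} is a holomorphic map $K$ on $|\im\phi|<|\im\omega|+\delta$ such that $K(\phi)-(\phi,J)$ is periodic and bounded by $\delta^{L/4}$, and (\ref{gen}) sends $K(\phi)$ to $K(\phi+\omega)$ for real $\phi$.

\begin{lemma}\label{lcirc}
Assume $(\mathrm S_\delta)$ and $|\im\omega|\ge\delta$.
\begin{itemize}
\item[(i)] Small circles exist, and all have the same action $A(\omega)$. It is independent of $\delta$, holomorphic in $\omega$ and in parameters, and $|A(\omega)-J|\le\delta^{-C}\ve$ with an absolute constant $C$.
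\item[(ii)] Let $\tilde N+\tilde P$ satisfy $(\mathrm S_\delta)$ at $\omega=\tilde N'(\tilde J)$, with $|\tilde J-J|\le\delta^{L/2}$. If the two maps are conjugate by an exact holomorphic map $\Phi$ with $|\Phi-\id|\le\delta^{L/2}$ on $W$, then $\tilde A(\omega)=A(\omega)$.
\end{itemize}
\end{lemma}

\subsection{On the irregularity at a resonance}

A \emph{graded family} is a generating function $N^t(I)+P^t(\theta,I)$, holomorphic also in $t$ near $0$, such that $(N^0)''\ne0$, $P^0=0$, and the coefficient of $t^j$ in $P^t$ is a trigonometric polynomial of degree at most $j$. Let $J(t,\omega)$ be a holomorphic solution of $(N^t)'(J)=\omega$.

\begin{lemma}\label{lgr}
A graded family determines meromorphic functions $A_j(\omega)$, $j\ge0$, with $A_0=J(0,\omega)$. The poles of $A_j$ are rational numbers $p/q$ with $q\le j$. If $(\mathrm S_\delta)$ holds at $\omega$ for all $|t|\le T$, then:
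\begin{itemize}
\item[(i)] $|A_j(\omega)|\le T^{-j}\bigl(\frac12+\max_{|t|\le T}|J(t,\omega)|\bigr)$, provided that $\dist(k\omega,\BZ)\ge\delta$ for $1\le k\le j$;
\item[(ii)] the action equals $\sum_jA_j(\omega)t^j$ for $|t|<T$, provided that $|\im\omega|\ge\delta$.
\end{itemize}
\end{lemma}

Let $o_j\ge0$ be the order of the pole of $A_j$ at $p/q$. The \emph{Newton polygon at $p/q$} is the convex hull of the quadrants $\{(a,b);\ a\ge j,\ b\le o_j\}$, $j\ge0$. Its largest slope, $\sup_{j\ge1}o_j/j$, is the \emph{irregularity at $p/q$}.

\begin{prop}\label{pirr}
The irregularity at $p/q$ is at most $L/q$.
\end{prop}

\subsection{Main results}

\begin{theo}[Main Theorem]\label{main}
Assume A$_1$), A$_2$), A$_3$), and that $B$ converges.
\begin{itemize}
\item[(i)] The map $F$ is integrable. Every neighborhood of $\Sigma$ contains an analytic closed curve which is fixed pointwise by an iterate of $F$.
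\item[(ii)] If $F$ is of Type 2 and $B''(0)\ne0$, then a real analytic area-preserving change of variables conjugates $F$ to its normal form near $\Sigma$.
\end{itemize}
\end{theo}

In (i) we do not claim that $\mathcal I$ is analytic on $\Sigma$ itself. The second assertion of (i) gives a criterion which can be checked on a given map.

\begin{corol}\label{cor}
Assume A$_1$), A$_2$), A$_3$). If no iterate of $F$ has an analytic arc of fixed points, then $B$ diverges.
\end{corol}

Theorem~\ref{main} rests on a uniqueness theorem for series whose irregularities are as in Proposition~\ref{pirr}.

\begin{theo}[Quasianalyticity]\label{tq}
Let $\omega_0\in\BR$ and $0<x_0<1/2$. Let $x:X\to\{0<|x|<x_0\}$ be a connected covering with finitely many sheets, and put $\omega=\omega_0+x$. Let $c>0$. Suppose either that $\ell(x)=c\log(1/|x|)$, or that $\ell(x)=c$ and $\omega_0$ is rational or a Bruno number. Let $g_j$, $j\ge0$, be meromorphic functions on $X$ such that
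\begin{itemize}
\item[q$_1$)] the poles of $g_j$ lie over points $\omega=p/q$ with $q\le j$, and have order at most $Lj/q$,
\item[q$_2$)] $|g_j|\le e^{-j\ell(x)}$ wherever $\dist(k\omega,\BZ)\ge|x|^{10}$ for $1\le k\le j$,
\item[q$_3$)] $g=\sum_jg_j$ is $O(|x|^M)$ for every $M$ over the imaginary axis.
\end{itemize}
Then $g$ vanishes identically over the two discs $\pm\im x>|x|^2/x_0$.
\end{theo}

\noindent\textbf{Example 1.} The H\'enon map $(y_{l-1},y_l)\mapsto(y_l,y_{l+1})$ is given by
$$y_{l+1}+y_{l-1}-2\gamma y_l=y_l^2,\qquad\gamma=\cos2\pi\omega_0 .$$
The substitution $y_l=a\cos2\pi(\phi+l\omega)+O(a^2)$ gives
$$2\cos2\pi\omega=2\gamma+\frac{4\gamma+1}{4(1-\gamma)(2\gamma+1)}\,a^2+\cdots,$$
so A$_3$) holds at the origin if $\gamma\ne-1/4$. The complex orbits of a given period satisfy $\max|y_l|\le4$. They form a bounded algebraic set, which is therefore finite. Hence $B$ diverges for every irrational $\omega_0$ with $\gamma\neq-1/4$.

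\medskip
\noindent\textbf{Example 2.} The standard map is given by $y_{l+1}-2y_l+y_{l-1}=-\kappa\sin y_l$, $\kappa\ne0$. Along an arc of periodic points, let $d\ge1$ be the dimension over $\mathbb Q$ of the span of the functions $y_l$ modulo constants. Ax's theorem \cite{Ax} states that the $y_l$ and the $e^{iy_l}$ generate a field of transcendence degree at least $d+1$ over $\BC$. The equation bounds this degree by $d$, so there is no such arc. Thus $B$ diverges at the origin if $2-\kappa=2\cos2\pi\omega_0$ with $\omega_0$ irrational; here $2\cos2\pi\omega=2-\kappa+\kappa a^2/8+\cdots$. It also diverges at every analytic invariant graph on which the map is analytically conjugate to a Bruno rotation, since the twist property gives $B''(0)\ne0$.

\section{Some preparatory results}\label{s3}

In this section $C$ denotes absolute constants which do not depend on $L$. We take $L$ large with respect to them.

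\subsection{On the invariance equation}

\begin{proof}[Proof of Lemma~\ref{lcirc}]
We look for $K(\phi)=(\phi+\xi(\phi),J+\eta(\phi-\omega))$ with $\xi_0=0$. For $w=(\xi,\eta)$, put
$$f^1(w)=N'(J+\eta)-\omega-N''(J)\eta+P_I(\phi+\xi,J+\eta),\qquad f^2(w)=P_\theta(\phi+\xi,J+\eta).$$
The invariance of $K$ is the case $\lambda=0$ of the system
\begin{equation}\label{inv}
\xi(\phi+\omega)-\xi(\phi)-N''(J)\eta(\phi)=f^1,\qquad \eta(\phi-\omega)-\eta(\phi)+\lambda=f^2 .
\end{equation}
Let $a_k=e^{2\pi ik\omega}-1$. With $\lambda=\langle f^2\rangle$, the system reads $w=\mathcal Lf(w)$, where $\mathcal L$ is defined by
\begin{equation}\label{lin}
\xi_0=0,\quad\eta_0=-\frac{f^1_0}{N''(J)},\qquad
\eta_k=\frac{f^2_k}{a_{-k}},\quad \xi_k=\frac{N''(J)\eta_k+f^1_k}{a_k}\quad(k\ne0).
\end{equation}
We use the Banach algebra norms $\|\xi\|_s=\sum|\xi_k|e^{2\pi s|k|}$, $0\le s\le|\im\omega|+\delta$. Since $|a_k|\ge C^{-1}\min\{1,\dist(k\omega,\BZ)\}$, we have $\|\mathcal L\|\le\delta^{-C}$. By Cauchy's estimates, the coefficient of $\xi^a\eta^b$ in $P(\phi+\xi,J+\eta)$ has norm at most $C\delta^{-1}\ve(2/\delta)^{a+b}$. Thus, for $\|w\|_s\le\delta/8$,
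\begin{equation}\label{maj}
\|\mathcal Lf(w)\|_s\le\delta^{-C}(\ve+\|w\|_s^2),\qquad \|\mathcal LDf(w)\|\le\delta^{-C}(\ve+\|w\|_s).
\end{equation}
So $\mathcal Lf$ is a contraction of the ball of radius $\delta^{L/5}$, for each $s$, and its fixed point satisfies $\|w\|_s\le\delta^{-C}\ve$. By (\ref{inv}), $\eta(\phi-\omega)$ obeys a bound of the same form.

Write $(\theta,I)=K(\phi)$ and $(\theta_1,I_1)=K(\phi+\omega)$. Then (\ref{inv}) says that
$$dS(\theta,I_1)=(I+\lambda-I_1)\,d\theta+(\theta_1-\theta)\,dI_1 .$$
Integration over a period gives $\lambda=\oint I_1d\theta_1-\oint I\,d\theta$, which is zero by Cauchy's theorem. Hence $K$ is a small circle. Its action is
\begin{equation}\label{act}
A=J+\eta_0+\langle\eta(\phi-\omega)\xi'(\phi)\rangle=J+O(\delta^{-C}\ve).
\end{equation}

For any other small circle, the shift $\phi\mapsto\phi-\xi_0$ makes $\xi_0=0$ and keeps the action. We then have a fixed point with $\|w\|_0\le C\delta^{L/4-1}\le\delta^{L/5}$, which must be ours. Uniqueness in this ball also shows that $A$ does not depend on $\delta$. The holomorphic dependence follows from the uniform contraction.

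In (ii), $\Phi\circ K$ is a small circle of the second map, and it has the same action as $K$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lgr}]
For a graded family, $f(w)=O(t)+O(w^2)$. So $w=\mathcal Lf(w)$ has a unique formal solution $\sum_{j\ge1}w^{[j]}t^j$, in which $w^{[j]}$ is computed from the preceding terms. By induction, $w^{[j]}$ has degree at most $j$, and involves only the divisors $a_k$ with $|k|\le j$. We define $A_j$ by inserting this series in (\ref{act}). The assertion on the poles and (ii) follow.

For (i), compose $\mathcal L$ with the projection on the modes $|k|\le j$. Then (\ref{maj}) holds again. The new fixed point is holomorphic for $|t|\le T$, and its first $j$ Taylor coefficients are $w^{[1]},\dots,w^{[j]}$. It remains to apply Cauchy's estimate to (\ref{act}).
\end{proof}

\subsection{On the Newton polygon}

\begin{lemma}\label{lconj}
Let $F$ be generated by $N+P$ and $\Phi$ by $Y$, and put
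$$Z=P+Y(\theta+N'(I),I)-Y(\theta,I).$$
Assume that $|N''|\le\delta^{-1}$ and $|P|,|Y|\le\ve\le\delta^L$ within distance $\delta$ of a point $(\theta,I)$, and that $|Y|\le\ve$ within distance $\delta$ of $(\theta+N'(I),I)$. Then the generating function $\tilde S$ of $\Phi\circ F\circ\Phi^{-1}$ is holomorphic at $(\theta,I)$, and $|d(\tilde S-N-Z)|\le\delta^{-C}\ve^2$ there.
\end{lemma}
\begin{proof}
All the implicit equations involved are solved by contraction. We mark images under $\Phi$ by a tilde. Up to $O(\delta^{-C}\ve^2)$, we have
\begin{align*}
\tilde I-\tilde I_1&=P_\theta+Y_\theta(\theta_1,I_1)-Y_\theta(\theta,I),\\
\tilde\theta_1-\tilde\theta-N'(\tilde I_1)&=P_I+N''Y_\theta(\theta_1,I_1)+Y_I(\theta_1,I_1)-Y_I(\theta,I).
\end{align*}
With the same error, the right-hand sides are $Z_\theta$ and $Z_I$ at $(\tilde\theta,\tilde I_1)$. We conclude by (\ref{form}).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pirr}]
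We work near $t=0$ and near the point $I$ where $(N^0)'=p/q$. Suppose that $P^t=t^jV+O(t^{j+1})$ with $j<q$. Since $V$ has degree less than $q$, the equation
$$Y(\theta+(N^0)'(I),I)-Y(\theta,I)=V_0-V$$
has a holomorphic solution of degree at most $j$. By Lemma~\ref{lconj}, the map generated by $t^jY$ transforms the family into $N^t+t^jV_0+O(t^{j+1})$.

The new family is graded. Indeed, the series whose $j$-th coefficient has degree at most $j$, for all $j$, form a ring. This ring is stable under differentiation, under the shift $\theta\mapsto\theta+(N^0)'(I)$, and under the addition to $\theta$ and $I$ of its own elements of order $O(t)$.

After $q-1$ steps we reach a graded family with $P^t=O(t^q)$. Lemma~\ref{lcirc}(ii), used for a fixed non-real $\omega$ and small $t$, shows that the functions $A_j$ have not changed. Now fix $j$ and let $\delta=|\omega-p/q|$ tend to $0$. Then $\dist(k\omega,\BZ)\ge\delta$ for $1\le k\le j$, and $(\mathrm S_\delta)$ holds for $|t|\le c\delta^{L/q}$, with some $c>0$. Lemma~\ref{lgr}(i) gives $A_j(\omega)=O(\delta^{-Lj/q})$.
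\end{proof}

\subsection{On the coordinates near $\Sigma$}

Put $I=\rho^\mu$, where $\mu=2$ in Type 1 and $\mu=1$ in Type 2. Primes on $B$ and $N$ always denote derivatives in $I$. Assume that $B$ converges. By A$_3$),
\begin{equation}\label{freq}
\omega(\rho):=B'=\omega_0+c_0\rho^\nu+\cdots,\qquad c_0\ne0,\quad\nu\ge1 .
\end{equation}

\begin{lemma}\label{lprep}
For every large $M$ there are coordinates $(\theta^{(M)},I^{(M)})$, obtained by an exact real analytic change of variables, with the following properties.
\begin{itemize}
\item[(i)] $F$ is generated by $B+P$, where $P$ is real, holomorphic in $(\theta,\rho)$ near $\BT\times\{0\}$, and $O(\rho^M)$.
\item[(ii)] For $M'\ge M$, the change to the coordinates of order $M'$ is holomorphic in $(\theta,\rho)$ and differs from the identity by $O(\rho^M)$.
\item[(iii)] In Type 1, $|P_k|\le C_M|\rho|^{M+|k|/3}$ for small $\rho$ and all $k\ne0$.
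\end{itemize}
\end{lemma}
\begin{proof}
Match the formal change of variables of Proposition~\ref{pbnf} to an order $M_1$ much larger than $M$. The closed form (\ref{form}) vanishes on $\rho=0$, both for $F$ and for the changes of variables, so it is exact. This gives (i) and (ii).

In Type 1, consider the complex variables $z_\pm=\rho e^{\pm2\pi i\theta}$. Then $F$ differs from $z_\pm\mapsto e^{\pm2\pi iB'(z_+z_-)}z_\pm$ by $O((|z_+|+|z_-|)^{M_1})$. Where $e^{2\pi|\im\theta|}\le|\rho|^{-1/2}$ we have $|\rho|^{3/2}\le|z_\pm|\le|\rho|^{1/2}$, and so $\rho_1/\rho=1+O(|\rho|^{(M_1-3)/2})$. By Rouch\'e's theorem we may solve for $\rho$ in the region $e^{2\pi|\im\theta|}\le|\rho_1|^{-1/3}$. There $P_\theta=I-I_1$ is holomorphic and $O(|\rho_1|^M)$, which gives (iii).
\end{proof}

\section{Proof of Theorem~\ref{tq}}\label{s4}

In this section $n$ is large, and the constants may depend on the data of the theorem. We put $\ell_n=\ell(2^{2-n})$ and $G_Q=\sum_{j\le Q}g_j$.

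\subsection{On the total irregularity in an annulus}

Let $E_n$ be the set of rational numbers with $2^{-n-1}\le|p/q-\omega_0|\le2^{2-n}$. Two fractions with denominators at most $D$ are at distance at least $D^{-2}$. So at most one element of $E_n$ has $q\le2^{n/3}$, and we call it exceptional. Put $b_n=n2^{-n/3}+1/q$ if $p/q\in E_n$ is exceptional, and $b_n=n2^{-n/3}$ if there is no such element.

\begin{lemma}\label{lb}
We have $b_n\to0$ and $\sum nb_n/\ell_n<\infty$.
\end{lemma}
\begin{proof}
If $\omega_0$ is rational, there is no exceptional element for large $n$. Otherwise, an exceptional element satisfies $|p/q-\omega_0|<1/(2q^2)$, so it is a convergent $p_i/q_i$. A convergent belongs to at most four sets $E_n$. For these, $2^{2-n}\ge1/(2q_iq_{i+1})$, so $n\le C\log q_{i+1}$. Hence $\sum b_n<\infty$ always, and $\sum nb_n<\infty$ if $\omega_0$ is a Bruno number.
\end{proof}

We choose $r_n\in[2^{-n},\frac32 2^{-n}]$ so that the distance from $r_n$ to $|p/q-\omega_0|$ is at least $2^{-n}/10$ for the exceptional element of $E_n$, and at least $2^{-8n}$ for all fractions with $q\le4^n$. This is possible, because the excluded set has measure at most $2^{-n}/5+C2^{-4n}$. Put
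$$\Gamma_n=\{|x|=r_n\}\subset X,\qquad X_n=\{r_{n+1}\le|x|\le r_{n-1}\}\subset X .$$
Then $4/3\le r_{n-1}/r_n\le3$, and q$_2$) applies on all of $\Gamma_n$ for $j\le4^n$.

\begin{lemma}\label{lu}
For each $Q\ge1$ there is a subharmonic function $u$ near $X_n$ (possibly $-\infty$) such that
$$u\le\log|G_Q|\ \text{ on }X_n,\qquad u\ge\log|G_Q|-CQ(b_n+2^{-n}Q)\ \text{ on }\Gamma_n .$$
\end{lemma}
\begin{proof}
Put
$$u=\log|G_Q|-LQU,\qquad U=\sum_{p/q\in E_n,\ q\le Q}\frac1q\log\frac{2^{3-n}}{|\omega-p/q|}.$$
Every term of $U$ is positive on $X_n$, and $u$ is subharmonic by q$_1$). Let us bound $U$ at a point of $\Gamma_n$. The exceptional element contributes at most $C/q$.

We divide the other elements into blocks $D\le q<2D$, with $D=2^{n/3},2^{n/3+1},\dots$ The points of a block are $(2D)^{-2}$ apart. The function $y\mapsto\log^+(2^{3-n}/|\omega-y|)$ on $\BR$ is monotone on each side of $\operatorname{Re}\omega$ and has integral at most $C2^{-n}$. We compare the sum over the block with this integral, leaving aside the nearest point on each side. If $Q\le4^n$, the function is at most $Cn$ at these two points, and so the block contributes at most $C(2^{-n}D+n/D)$. Summing over $D\le Q$ gives the lemma for $Q\le4^n$, which is the only range in which it is asserted and used below.
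\end{proof}

\subsection{Completion of the proof of Theorem~\ref{tq}}

Divide all the $g_j$ by one constant, so that the bounds of q$_2$), summed over $j\ge Q$, give at most $\frac12e^{-Q\ell(x)}$ for every $Q\ge0$. Define $m_n>0$ by
$$e^{-m_n}=\max_{\Gamma_n}|G_{4^n}|+e^{-3^n}.$$
For $Q\le4^{n-1}$ we have
\begin{equation}\label{trunc}
\max_{\Gamma_{n\pm1}}|G_Q|\le\min\{1,\ e^{-m_{n\pm1}}+e^{-Q\ell_n}\},\qquad
\max_{\Gamma_n}|G_Q|\ge e^{-m_n}-e^{-Q\ell_n}-e^{-3^n}.
\end{equation}
Suppose that $g\not\equiv0$ on some lift $\Delta$ of one of the two discs, say the upper one. We derive a contradiction in four steps.

\medskip
\noindent\textbf{Step 1.} We claim that $m_n/n\to\infty$. Fix $M$ and take $Q=\lceil Mn/c\rceil$. By q$_2$) and q$_3$), $|G_Q|\le2e^{-Mn}$ on the segments of $X_n$ over the imaginary axis. These segments cut $X_n$ into half-annuli of bounded shape. From any point of $\Gamma_n$, their harmonic measure is at least an absolute constant $\kappa\in(0,1)$. Since $u\le0$ on $\Gamma_{n\pm1}$, Lemma~\ref{lu} gives $\log|G_Q|\le-\kappa Mn+o(n)$ on $\Gamma_n$. By (\ref{trunc}), $\liminf m_n/n\ge\kappa M$.

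\medskip
\noindent\textbf{Step 2.} We claim that $m_n=o(2^n)$. The variable $\zeta=-1/x-i/x_0$ identifies $\Delta$ with the upper half-plane. There $g$ is holomorphic and $|g|\le1$, so
$$a=\inf_\Delta\frac{-\log|g|}{\im\zeta}\in[0,\infty),$$
and $v=\log|g|+a\im\zeta$ is subharmonic and nonpositive. The set $\Gamma_n\cap\Delta$ is the arc $|\zeta+i/x_0|=R$, where $R=1/r_n$, and $|g|\le e^{-m_n}$ on it.

Suppose that $m_n\ge\kappa_1R$ for some $\kappa_1>0$ and infinitely many $n$. Then $v\le-\kappa_1R/2$ on the part of the arc where $\im\zeta\le\kappa_1R/(2a+1)$. Consider the region between the arc and the real axis, with corners $\pm R'$. The function $\log\frac{R'+\zeta}{R'-\zeta}$ maps it onto a strip whose width tends to $\pi/2$. A fixed point $\zeta$ goes to $2\zeta/R+o(1/R)$, and the chosen part of the arc covers the upper edge outside a bounded set. Its harmonic measure at $\zeta$ is therefore at least $\kappa_2\im\zeta/R$ for large $R$, with $\kappa_2>0$ independent of $\zeta$. Hence $v\le-\frac12\kappa_1\kappa_2\im\zeta$ on $\Delta$, against the definition of $a$.

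\medskip
\noindent\textbf{Step 3.} The sequence $m_n$ is almost concave. Let $\bar m_n=\max_{i\le n}m_i$, and take $Q=\lceil2\bar m_{n+1}/\ell_n\rceil$. By Steps 1 and 2, $Q\le3\bar m_{n+1}/\ell_n=o(2^n)$. Moreover $e^{-Q\ell_n}$ and $e^{-3^n}$ are at most $e^{-n}e^{-m_i}$ for $|i-n|\le1$. So (\ref{trunc}) and Lemma~\ref{lu} give
$$\max_{\Gamma_{n\pm1}}u\le-m_{n\pm1}+e^{-n},\qquad\max_{\Gamma_n}u\ge-m_n-Ce^{-n}-CQ(b_n+2^{-n}Q).$$
The maximum of $u$ on $|x|=r$ is a convex function of $\log r$. For the slopes $d_n=(m_n-m_{n-1})/\log(r_{n-1}/r_n)$, this yields
$$d_{n+1}\le d_n+CV_n\bar m_{n+1},\qquad V_n=b_n/\ell_n+2^{-n}\bar m_{n+1}.$$

\noindent\textbf{Step 4.} Let $\bar d_n=\max\{1,\max_{i\le n}d_i\}$. Then
\begin{equation}\label{gron}
\bar d_{n+1}\le\bar d_n+CV_n\bar m_{n+1},\qquad\bar m_{n+1}\le\bar m_n+2\bar d_{n+1}.
\end{equation}
By Step 2, $V_n\to0$. So $y_n=\bar m_n+10\bar d_n$ satisfies $y_{n+1}\le\frac65y_n+o(y_{n+1})$, and $\bar m_n=O((4/3)^n)$. With Lemma~\ref{lb}, this improves the information on $V_n$ to $\sum nV_n<\infty$.

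The second inequality in (\ref{gron}) gives $\bar m_{n+1}\le Cn\bar d_{n+1}$. The first one then gives $(1-CnV_n)\bar d_{n+1}\le\bar d_n$. Hence $\bar d_n$ is bounded and $m_n=O(n)$, which contradicts Step 1. \qed

\section{Proof of Theorem~\ref{main}}\label{s5}

Theorem~\ref{tq} will show that the action continues holomorphically across the real axis. We first prove that this property implies integrability.

\subsection{On the resonant terms}

We fix a large constant $\Lambda$, and then a small constant $\sigma_0$. The constants $C$ below may depend on $L$, but not on $\Lambda$ or $\sigma_0$.

\begin{defin}\label{dmod}
A model consists of real numbers $J$, $\tau$, $\ve>0$ and $h,r\in(0,1]$, a real holomorphic function $N$ on the disc $|I-J|<r$, and a real holomorphic function $P$ with $|P|\le\ve$ on
$$D_N(h,r)=\{|I-J|<r,\ |\im\theta|<h,\ |\im(\theta+N'(I))|<h\}.$$
With $\sigma=\ve^{1/\Lambda}$, we require that
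$$\sigma\le\sigma_0,\qquad h,\ r,\ |\tau|,\ |\tau|^{-1}\ge\sigma^{1/2},\qquad100|\tau|r\le h,\qquad|N''/\tau-1|\le\tfrac12-\sigma .$$
\end{defin}

The function $N'$ multiplies distances by a factor between $|\tau|/2$ and $3|\tau|/2$. In particular it is injective, and $\frac12|\tau\im I|\le|\im N'(I)|\le h/50$. Shifting the contour of integration, we get
\begin{equation}\label{four}
|P_k(I)|\le\ve e^{-2\pi|k|h}\max\{1,|e^{2\pi ikN'(I)}|\}.
\end{equation}
Lemma~\ref{lcirc} applies with $\delta=\sigma^8$ at $\omega=N'(I)$, for $I$ in the convex sets
$$U^\pm=\{|I-J|<r-\sigma^7,\ \pm\im I>\sigma^7\}.$$

We call the model \emph{regular} if there is a holomorphic function $\mathcal A$ on the range of $N'$, with $|\mathcal A|\le1$, such that $A=\mathcal A$ near the two points $N'(J\pm ir/2)$. By analytic continuation, $A=\mathcal A$ then holds on $N'(U^\pm)$. Hence any model obtained by restricting a regular model is regular. Note also that $|J|\le2$ for a regular model.

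Put $Q=\sigma^{-2}$. A point $I_*$ is \emph{resonant} if $N'(I_*)=p/q$ with $q\le Q$. Resonant points are real, and at least $\sigma^5$ apart. The \emph{resonant terms} are the numbers $P_k(I_*)$ with $q\mid k$, $0<|k|\le Q$ and $|I_*-J|<r-\sigma$. We consider the condition
$$|P_k(I_*)|\le\ve^{6/5}e^{-2\pi|k|h'}\quad\text{for all resonant terms.}\leqno{\quad(\mathrm R_{h'})}$$

\begin{lemma}\label{lpos}
A regular model satisfies $(\mathrm R_{h/2})$.
\end{lemma}
\begin{proof}
Let $I\in U^\pm$ and $\omega=N'(I)$. By (\ref{lin}) and (\ref{maj}), the small circle is given, up to $O(\sigma^{-C}\ve^2)$, by
$$\eta_0=-\frac{P_0'}{N''},\qquad\eta_k=\frac{2\pi ikP_k}{a_{-k}},\quad\xi_k=\frac{N''\eta_k+P_k'}{a_k}\quad(0<|k|\le Q).$$
The omitted modes contribute $O(\sigma^{-C}e^{-1/\sigma})$, by (\ref{four}). Let $\xi,\eta$ denote these trigonometric polynomials. From (\ref{lin}) and (\ref{act}) we get $A(\omega)=R(I)+O(\sigma^{-C}\ve^3)$, where
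$$R(I)=I-\frac1{N''}\Bigl\langle P_I+P_{I\theta}\xi+P_{II}\eta+\tfrac12N'''\eta^2\Bigr\rangle+\sum_k2\pi ik\,e^{2\pi ik\omega}\eta_{-k}\xi_k .$$
The function $R$ is meromorphic in the whole disc, with poles at resonant points only. At such a point $I_*$, the bracket has at most a double pole. In the last sum, $a_k\sim2\pi ikN''(I_*)(I-I_*)$ for $q\mid k$. Since $P$ and $I_*$ are real, $P_{-k}(I_*)=\overline{P_k(I_*)}$. Therefore
$$E(I)=(I-I_*)^3\bigl(R(I)-\mathcal A(N'(I))\bigr)$$
is holomorphic for $|I-I_*|\le\sigma^6$, and
\begin{equation}\label{sq}
E(I_*)=N''(I_*)^{-2}\sum_{q\mid k,\ 0<|k|\le Q}|P_k(I_*)|^2 .
\end{equation}

On the circle $|I-I_*|=\sigma^6$ we have $|R-I|\le\sigma^{-C}\ve$, so $|E|\le1$. Except for a proportion $O(\sigma)$, this circle lies in $U^+\cup U^-$, where $|E|\le\sigma^{-C}\ve^3$. As $\log|E|$ is subharmonic, $|E(I_*)|\le(\sigma^{-C}\ve^3)^{0.99}$. There is no cancellation in (\ref{sq}), so $|P_k(I_*)|\le\ve^{7/5}$. The geometric mean of this bound and (\ref{four}) is $(\mathrm R_{h/2})$.
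\end{proof}

\begin{lemma}\label{lstep}
Let a regular model satisfy $(\mathrm R_{h'})$ with $h/2\le h'\le h$. Then there is a real exact map $\Phi$ such that
$$|\Phi^{\pm1}-\id|\le\ve^{3/4}\quad\text{for }|\im\theta|<h'-3\sigma,\ |I-J|<r-3\sigma ,$$
and which conjugates the map of the model to the map generated by $N_++P_+$, where
$$N_+=N+P_0,\qquad|P_+|\le\ve^{9/8}\quad\text{on }D_{N_+}(h'-5\sigma,r-5\sigma).$$
Every model with $\ve_+=\ve^{9/8}$ which is obtained by restricting $N_+$ and $P_+$ is regular.
\end{lemma}
\begin{proof}
Write $a_k(I)=e^{2\pi ikN'(I)}-1$. For $0<|k|\le Q$ put
$$T_k(I)=\sum_{I_*}\frac{P_k(I_*)}{a_k'(I_*)(I-I_*)},\qquad Y_k=T_k-\frac{P_k}{a_k}.$$
Here $I_*$ runs over the zeros of $a_k$ in $|I-J|<r-\sigma$. There are at most $\sigma^{-C}$ of them, and $Y_k$ is holomorphic in this disc.

Let $|I-J|\le r-\frac32\sigma$, and let $I$ be at distance at least $\sigma^6$ from the zeros. Then $\max\{1,|e^{2\pi ikN'}|\}\le\sigma^{-C}|a_k|$. By $(\mathrm R_{h'})$ and (\ref{four}),
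$$|T_k|\le\sigma^{-C}\ve^{6/5}e^{-2\pi|k|h'},\qquad|Y_k|\le\sigma^{-C}\ve e^{-2\pi|k|h'} .$$
In the omitted discs $|a_k|\le1$. By the maximum principle, the same bounds hold in them for $a_kT_k$ and $Y_k$, as long as $|I-J|\le r-2\sigma$. So the real function $Y=\sum Y_ke_k$ is bounded by $\sigma^{-C}\ve$ for $|\im\theta|\le h'$ and $|I-J|\le r-2\sigma$. Let $\Phi$ be the map generated by $Y$.

The function $Z$ of Lemma~\ref{lconj} is
$$Z=P_0+\sum_{0<|k|\le Q}a_kT_ke_k+\sum_{|k|>Q}P_ke_k .$$
On $D_N(h'-\sigma,r-2\sigma)$, the shape of the domain gives
$$|a_ke_k|=|e_k(\theta+N')-e_k(\theta)|\le2e^{2\pi|k|h'},\qquad|P_ke_k|\le\ve e^{-2\pi|k|\sigma}.$$
Hence $|Z-P_0|\le\sigma^{-C}\ve^{6/5}$. We apply Lemma~\ref{lconj} on $D_N(h'-4\sigma,r-4\sigma)$, with $\delta=\sigma^2$ and with $\sigma^{-C}\ve$ in place of $\ve$. The conjugated map is exact. Integrating from $(0,J)$ to $(0,I)$ and then to $(\theta,I)$, we find $\tilde S=N+Z+O(\sigma^{-C}\ve^2)$. This gives the bound on $P_+$.

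For the last assertion, let $J_+$ and $r_+$ be the new center and radius; note that $r_+\ge\sigma$. The range of $N_+'$ lies in that of $N'$. For $I$ near $J_+\pm ir_+/2$ we have $N_+'(I)=N'(\hat I)$, with $\hat I\in U^\pm$ and $|\hat I-I|\le\ve^{3/4}$. Lemma~\ref{lcirc}(ii), with $\delta=\sigma^8$, shows that the new action equals $\mathcal A$ at this frequency.
\end{proof}

In this step $N''/\tau$ changes by at most $\sigma^{-C}\ve\le\sigma/2$, while $\sigma$ becomes $\sigma^{9/8}\le\sigma/2$. So the last condition of Definition~\ref{dmod} is preserved, with the same $\tau$.

\subsection{On the integrability of regular models}

Lemma~\ref{lpos} costs half of the width of the strip. We therefore iterate twice: first to find circles of periodic points, and then to obtain an analytic conjugacy. In this subsection $F$ is the map generated by $N+P$.

\begin{lemma}\label{lc0}
For a regular model there is a continuous curve $K:\BT\to\BT\times\BR$ such that $|K(\phi)-(\phi,J)|\le\ve^{1/2}$ and $F(K(\phi))=K(\phi+N'(J))$.
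\end{lemma}
\begin{proof}
Apply Lemmas~\ref{lpos} and~\ref{lstep} repeatedly, with
$$\ve_{n+1}=\ve_n^{9/8},\qquad h_{n+1}=h_n/4,\qquad r_{n+1}=r_n/4,$$
and with the real centers $J_n$ defined by $N_n'(J_n)=N'(J)$. Then $|J_{n+1}-J_n|\le\ve_n^{3/4}$, and we have a regular model at every stage. On the real annulus $|I-J_n|<r_n/2$, Cauchy's estimate gives $|D\Phi_n^{-1}-\id|\le\ve_n^{1/2}$. Hence the curves
$$K_n(\phi)=\Phi_0^{-1}\circ\cdots\circ\Phi_{n-1}^{-1}(\phi,J_n)$$
converge uniformly, and satisfy the invariance equation up to $O(\ve_n^{1/2})$. Their limit is $K$.
\end{proof}

\begin{prop}\label{pint}
Consider a regular model with $h,r\ge\sigma^{1/4}$. There is a real exact holomorphic map $\Psi$, with $|\Psi-\id|\le\ve^{1/2}$ for $|\im\theta|<h/2$ and $|I-J|<r/2$, which conjugates $F$ on the real annulus $|I-J|<r/3$ to a map $(\theta+N_\infty'(I),I)$. Moreover $N_\infty''$ does not vanish.
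\end{prop}
\begin{proof}
Let $I_*$ be resonant, with $N'(I_*)=p/q$ and $|I_*-J|<r-\sigma^{1/2}$. For $|\im\theta|\le h-2\sigma$ and $|I-I_*|\le\ve^{1/3}$, the iterates $(\theta_l,I_l)=F^l(\theta,I)$ with $l\le q$ are defined, and
$$\theta_l=\theta+lN'(I)+O(\sigma^{-C}\ve),\qquad I_l=I+O(\sigma^{-C}\ve).$$
By Rouch\'e's theorem, the equation $\theta_q=\theta+p$ has exactly one solution $I=\iota(\theta)$ in this disc. It is holomorphic, and $\iota=I_*+O(\sigma^{-C}\ve)$. For this value of $I$, (\ref{gen}) gives
$$I-I_q=\sum_{l=0}^{q-1}P_\theta(\theta+lp/q,I_*)+O(\sigma^{-C}\ve^2).$$

Apply Lemma~\ref{lc0} to the restriction of the model to $|I-I_*|<\sigma^{1/2}$. It provides a periodic point of type $p/q$ above each real $\theta$, within $\ve^{1/2}$ of $I_*$. So $I-I_q$ vanishes for real $\theta$, and hence on the whole strip. Taking Fourier coefficients, we obtain
$$|P_k(I_*)|\le\sigma^{-C}\ve^2e^{-2\pi|k|(h-2\sigma)}\qquad(q\mid k,\ k\ne0).$$

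Thus the model restricted to the radius $r-\sigma^{1/2}$ satisfies $(\mathrm R_{h-2\sigma})$. By Lemma~\ref{lstep} we get a regular model with the same center and with
$$\ve_+=\ve^{9/8},\qquad h_+=(1-\sigma^{1/8})h,\qquad r_+=(1-\sigma^{1/8})r .$$
It satisfies the hypothesis of the proposition again, so we can iterate. Since $\prod(1-\sigma_n^{1/8})\ge3/4$, the maps $\Phi_n\circ\cdots\circ\Phi_0$ and the functions $N_n$ converge on the stated domain, and the perturbations tend to zero. The limits are $\Psi$ and $N_\infty$, and $|N_\infty''/\tau-1|\le1/2$.
\end{proof}

\subsection{Completion of the proof of Theorem~\ref{main}}\label{s53}

We return to the given map $F$. We use the coordinates of Lemma~\ref{lprep}, with $M$ large in terms of $L$, $\Lambda$ and $\nu$.

\medskip
\noindent\textbf{Step 1.} We compute the action. By (\ref{freq}), $x=\omega(\rho)-\omega_0$ makes a punctured neighborhood $X$ of $\rho=0$ a covering of $0<|x|<x_0$. Here $x_0$ is small, depending on $M$. Consider the graded family
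$$N=B+P_0,\qquad P^t=\sum_{k\ne0}t^{|k|}P_ke_k ,$$
which generates $F$ for $t=1$. The equation $N'(J)=\omega(\rho)$ has a solution $J=\hat\rho^{\,\mu}$, where $\hat\rho=\rho+O(\rho^{M-\mu-\nu+1})$ is holomorphic. The recursion of Lemma~\ref{lgr} therefore defines single-valued meromorphic functions $A_j$ on $X$. Put $g_0=J-\rho^\mu$, and $g_j=A_j$ for $j\ge1$. Then q$_1$) is Proposition~\ref{pirr}.

Let $\delta=|x|^{10}$. Since $|N''|\asymp|\rho|^{\nu-\mu}$, Lemma~\ref{lprep}(i) shows that $(\mathrm S_\delta)$ holds for $|t|\le T$, with a constant $T>1$. In Type 1, Lemma~\ref{lprep}(iii) allows us to take $T=|\rho|^{-1/4}$. By Lemma~\ref{lgr}(i), q$_2$) holds with $\ell=c\log(1/|x|)$ in Type 1, and with $\ell=c$ in Type 2.

By Lemma~\ref{lgr}(ii), $g=A-\rho^\mu$ where $|\im x|\ge\delta$. Let $M'\ge M$. By Lemmas~\ref{lcirc}(ii) and~\ref{lprep}(ii), for small $\rho$ we may compute $A$ in the coordinates of order $M'$, with $N=B$ and $J=\rho^\mu$. This gives $g=O(\delta^{-C}|\rho|^{M'})$, which is q$_3$). Theorem~\ref{tq} now yields
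\begin{equation}\label{key}
A(\omega(\rho))=\rho^\mu\qquad\text{for }|\im x|>|x|^2/x_0 .
\end{equation}

\noindent\textbf{Step 2.} We prove (ii), where $\mu=\nu=1$. Take $N=B$, $J=0$, $\tau=B''(0)$, a fixed small $h$, and $\ve=r^{M-1}$. For small $r$ this is a model with $h,r\ge\sigma^{1/4}$. By (\ref{key}) it is regular, with $\mathcal A=(B')^{-1}$. Proposition~\ref{pint} provides an analytic conjugacy $\Psi$.

The orbits on $\Sigma$ are dense, so $\Psi(\Sigma)$ is a horizontal circle, and by exactness it is $\Sigma$. On $\Sigma$, the map $\Psi$ commutes with an irrational rotation, so it is a rotation, which we can remove. The uniqueness in Proposition~\ref{pbnf} gives $N_\infty'=B'$.

\medskip
\noindent\textbf{Step 3.} We prove (i). Let $J=\rho^\mu$, with $\rho$ real, nonzero and small. Take $N=B$, $\tau=B''(J)$, a fixed small $h$, $\ve=|\rho|^{M-1}$ and $r=\kappa|J|$. The constant $\kappa>0$ is chosen so small that $|B''/\tau-1|\le1/4$ on the disc. Since $|\tau|r\asymp|\rho|^\nu$, we have a model with $h,r\ge\sigma^{1/4}$. At the points $J\pm ir/2$ we have $|\im x|\asymp|x|$, so the model is regular by (\ref{key}).

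Let $\mathcal I_J$ be the second component of $\Psi$. It is a first integral, and its level curves through the annulus $|I-J|<r/4$ are analytic closed curves. On them $F$ is conjugate to a rotation, with a strictly monotone angle. The rational angles give the curves of periodic points required in (i). Outside these countably many curves, $\mathcal I_J$ equals the action of the closure of the orbit, because $\Psi$ is exact.

This description involves neither $J$ nor $M$. So the functions $\mathcal I_J$ agree on overlaps, and define one analytic first integral $\mathcal I$ near $\Sigma$ and outside it. For every large $M$, Proposition~\ref{pint} and Cauchy's estimates show that the derivatives of order $k$ of $\mathcal I-I^{(M)}$ are $O(|\rho|^{(M-1)/2-Ck})$. Since $I^{(M)}$ is analytic on a full neighborhood of $\Sigma$, the function $\mathcal I$ extends to $\Sigma$ as a $C^\infty$ function, and $\mathcal I=I+o(I)$. \qed

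\section{A generalization}\label{s6}

Section~\ref{s53} uses only (\ref{freq}) and parts (i) and (ii) of Lemma~\ref{lprep}, provided that $\omega_0$ is rational or a Bruno number. We apply this remark with $\omega_0=0$.

Consider the billiard in a closed convex real analytic curve of positive curvature and length $1$. Let $L_n$ be the largest perimeter of an inscribed convex $n$-gon. Marvizi and Melrose \cite{MM} proved that there is an asymptotic expansion
\begin{equation}\label{mm}
L_n\sim1+\sum_{k\ge1}c_kn^{-2k}.
\end{equation}

\begin{theo}\label{tbil}
If the series (\ref{mm}) converges, then a neighborhood of the boundary of the phase cylinder is foliated by invariant essential circles.
\end{theo}
\begin{proof}
Let $\theta$ be the arc length, $\varphi$ the angle with the tangent, and $I=\rho^2=1-\cos\varphi$. The billiard map is exact and analytic in $(\theta,\rho)$ near $\rho=0$. It satisfies $\theta_1=\theta+a(\theta)\rho+O(\rho^2)$ with $a>0$, and $\rho_1=\rho+O(\rho^2)$.

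We recall the averaging of Lazutkin \cite{La}. Passing to $(\psi(\theta),I/\psi'(\theta))$, with $\psi'$ proportional to $a^{-2/3}$, replaces $a$ by a constant $c_0$. The generating function which vanishes on $\rho=0$ is then $S=\frac23c_0\rho^3+O(\rho^4)$. Suppose that $S_\theta=\rho^jV(\theta)+O(\rho^{j+1})$ with $j\ge4$. The map generated by $\rho^{j-1}y(\theta)$ satisfies
$$\tilde\theta=\theta+O(\rho^{j-3}),\qquad\tilde I=I-\rho^{j-1}y'(\theta)+O(\rho^j),$$
with holomorphic remainders. Hence $\tilde I-\tilde I_1=\rho^j(V+c_0y'')+O(\rho^{j+1})$. As $\langle V\rangle=0$, we can choose $c_0y''=-V$ and raise $j$ by one. The generating functions converge formally to a series $B$ in $\rho$. If $B$ converges, we have (\ref{freq}) and parts (i) and (ii) of Lemma~\ref{lprep}, with $\mu=2$, $\nu=1$ and $\omega_0=0$.

It remains to relate $B$ to (\ref{mm}). In the initial coordinates, an arc exceeds its chord by $I_1(\theta_1-\theta)-S$, since both quantities vanish on $\rho=0$ and have the differential $I_1d\theta_1-I\,d\theta$. The sum of this expression over a closed orbit is invariant under our changes of variables. Along a maximal $n$-gon, some step has $\rho=O(1/n)$. In coordinates of high order, $\rho$ is then constant along the orbit, and $B'=1/n$, up to high powers of $1/n$. Therefore
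$$1-L_n\sim nB^*(1/n),\qquad\text{where }B^*(\omega)=\omega I-B,\quad\omega=B' .$$
Since $dB^*/d\omega=\rho^2$, the convergence of (\ref{mm}) implies that of $\rho(\omega)$, and hence that of $B$. Steps 1 and 3 of Section~\ref{s53}, with $\rho>0$ in Step 3, give a first integral whose level curves form the foliation.
\end{proof}

\noindent\textbf{Remark.} The preprints \cite{O} state that a smooth convex table of positive curvature with such a foliation is an ellipse. Granting that result, which is not used elsewhere in this paper, the series (\ref{mm}) diverges for every real analytic table of positive curvature other than an ellipse.

\end{document}
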